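\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Linked orbits and edges of rotation sets for homeomorphisms of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\rot}{Rot}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{Id}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
Franks and Misiurewicz conjectured in \cite{fm} which segments can be the rotation set of a torus homeomorphism. Their conjecture excludes three kinds of segments. Le Calvez and Tal ruled out the first kind, and Avila announced an example of the second. We settle the third: a segment of rational slope without rational points is never a rotation set, nor even an edge of one. The periodic orbits needed in the proof are forced by the cyclic order of finitely many points at infinity, as in the fixed point theorems of Handel and Xavier.
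\end{abstract}

\section{Introduction}

The rotation set of Misiurewicz and Ziemian \cite{mz} is the basic invariant of a homeomorphism $f$ of $\T^2=\R^2/\Z^2$ isotopic to the identity. Given a lift $F:\R^2\to\R^2$ of $f$, it is the set $\rot(F)$ of all limits
$$\lim_{k\to\infty}\frac{F^{n_k}(z_k)-z_k}{n_k},\qquad z_k\in\R^2,\quad n_k\to+\infty .$$
This set is compact and convex, and a central problem is to decide which compact convex sets occur.

Throughout, a segment is not reduced to a point. Franks and Misiurewicz \cite{fm} conjectured in 1990 that a segment which is a rotation set either contains infinitely many rational points, or has irrational slope and a rational endpoint. That is, they conjectured that the following do not occur:
\begin{enumerate}
\item[(a)] irrational slope, and a rational point which is not an endpoint;
\item[(b)] irrational slope, and no rational point;
\item[(c)] rational slope, and no rational point.
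\end{enumerate}

Avila has announced an example of type (b). Type (a) was excluded by means of forcing theory, in a form which also applies to rotation sets with interior.

\begin{teo}\label{lct}{\bf \cite{lct}}
The boundary of $\rot(F)$ contains no segment of type (a).
\end{teo}

Type (c) has been excluded under additional hypotheses on $f$. This was done by Herman \cite{herman} for skew products over irrational rotations, by Koropecki, Passeggi and Sambarino \cite{kps} for extensions of irrational rotations, and by Kocsard \cite{kocsard}, using \cite{kps}, for minimal homeomorphisms. Passeggi and Sambarino \cite{ps} proved that a counterexample must have unbounded deviations in the direction perpendicular to the segment. To our knowledge the general case has remained open. Here we exclude type (c) with no hypothesis on $f$.

An {\it edge} of $\rot(F)$ is a segment which is the intersection of $\rot(F)$ with a supporting line. If $\rot(F)$ is a segment, it is its own edge. For a line $L\subset\R^2$ we write $\overline L$ for $L$ together with its point at infinity, and we call that point {\it rational} when $L$ has rational slope (vertical lines included).

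\begin{teo}\label{main}
Let $F$ be a lift of a homeomorphism of $\T^2$ isotopic to the identity, and let $I$ be an edge of $\rot(F)$, contained in the line $L$. If $\overline L$ has exactly one rational point, then this point is an endpoint of $I$.

In particular, every edge of rational slope contains infinitely many rational points.
\end{teo}

This decides the last case of the conjecture.

\begin{cor}\label{fmc}
If $\rot(F)$ is a segment, then one of the following holds:
\begin{enumerate}
\item it has rational slope and contains infinitely many rational points;
\item it has irrational slope and a rational endpoint;
\item it has irrational slope, and the whole line containing it misses $\Q^2$.
\end{enumerate}
\end{cor}

It also solves the realization problem for a natural class of polygons.

\begin{cor}\label{poly}
A convex polygon with non-empty interior, all of whose sides have rational slope, is a rotation set if and only if its vertices are rational.
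\end{cor}

For instance, $[0,\sqrt2]\times[0,1]$ is not a rotation set. Some comments on the statement and on its proof follow.

\subsubsection*{The theorem contains the result of Le Calvez and Tal.}
A segment of type (a) in the boundary would lie in an edge contradicting Theorem \ref{main}. We use neither Theorem \ref{lct} nor the partial results on type (c).

\subsubsection*{A rational endpoint can occur.}
Slowing down a linear flow of irrational slope near a point gives time-one maps whose rotation set is a segment of irrational slope with endpoint $0$; see \cite{fm}.

\subsubsection*{The hypothesis on $\overline L$ is needed.}
If $\varphi$ is continuous and $1$-periodic, the map $(x,y)\mapsto(x,y+\varphi(x))$ has rotation set $\{0\}\times[\min\varphi,\max\varphi]$. So the endpoints can be arbitrary when $\overline L$ has several rational points. When $\overline L$ has none we obtain no restriction, and Avila's example must be of this kind.

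\subsubsection*{The fixed points come from the cyclic order at infinity.}
Handel's theorem \cite{handel} and Xavier's extension of it \cite{xavier} show that finitely many cyclic order relations on the boundary of a disk force a fixed point, whatever the dynamics does elsewhere. This is the idea we borrow. We use it in the universal cover of the plane punctured along two orbits, whose braiding we control only in a bounded horizontal band. This control produces four arcs at infinity, arranged as in a hyperbolic Repeller/Attractor configuration of order two \cite{xavier}, and a lift which exchanges the two attracting arcs. Our lift extends to the whole closed disk, so we do not need the theorems of \cite{xavier} themselves, nor brick decompositions.

Studying lifts through the circle at infinity is Nielsen's method (see \cite{ht}), and the pattern of twists of opposite signs in Lemma \ref{planar} is the one in the constructions of Thurston and Penner \cite{penner}. For linking numbers of pairs of orbits see \cite{gg}. The action of $\Z^3$ generated by $F$ and the translations, with the associated projective viewpoint, was used by Kwapisz \cite{kw2}.\\

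Section \ref{prel} collects the results that we quote and defines the linking number of a slow orbit and a fast one. In Section \ref{tech} we show that three linking numbers of alternating signs force a periodic orbit. Theorem \ref{main} is proved in Section \ref{proof}, and its corollaries in Section \ref{last}.

\section{Preliminaries}\label{prel}

\subsection{Ergodic theory background.}

\begin{prop}\label{ext}{\bf \cite{mz}}
Every extreme point of $\rot(F)$ equals $\int_{\T^2}(F-\id)\,d\mu$ for some ergodic $f$-invariant probability measure $\mu$.
\end{prop}

\begin{prop}\label{atk}{\bf (Atkinson's lemma \cite{atkinson})}
Let $T$ be a homeomorphism of a compact metric space preserving a Borel probability measure. Let $\varphi$ be a continuous real function whose Birkhoff sums satisfy $S_n\varphi/n\to0$ almost everywhere. Given a Borel set $A$ and $\eta>0$, for almost every $x\in A$ there are infinitely many $n\geq1$ such that $T^n(x)\in A$ and $|S_n\varphi(x)|<\eta$.
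\end{prop}

The lemma is usually stated for an ergodic measure and a function of zero mean. The form above follows by ergodic decomposition.

\subsection{The circle at infinity.}\label{circle}

Let $O\subset\C$ be infinite, closed and discrete. Put $M=\C\setminus O$, and let $\pi:\D\to M$ be a holomorphic universal covering by the open unit disk. Since $M$ has no Green function, the deck group is of the first kind. Thus the endpoints of the lifts of closed geodesics are dense in $S^1=\partial\D$. We need the following classical property of such surfaces.

\begin{prop}\label{nielsen}{\bf (see \cite{handel}, \cite{cc})}
Every lift to $\D$ of a homeomorphism of $M$ extends to a homeomorphism of $\overline\D$.
\end{prop}

A {\it ray} is a proper continuous map from a half-open interval to $M$. The next lemma says that the lift of a ray lands at a point of $S^1$, and that proper homotopies do not move this point.

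\begin{lema}\label{land}
Let $R:[a,b]\times[0,1)\to M$ be continuous and proper, and let $\tilde R$ be a lift of $R$. As $s\to1$, $\tilde R(t,s)$ tends to a point of $S^1$ which does not depend on $t$.
\end{lema}

\begin{proof}
The accumulation set of $\tilde R$ as $s\to1$ is a non-empty compact connected subset of $S^1$. If it is not a point, its interior contains an endpoint of a lift $\tilde\gamma$ of a closed geodesic $\gamma$. Then each connected set $\tilde R([a,b]\times[s,1))$ has points on both sides of $\tilde\gamma$, so it meets $\tilde\gamma$. As $\gamma$ is compact, this contradicts properness.
\end{proof}

The lift of a ray which converges to a point of $O$ lands at a parabolic fixed point. Different points of $O$ give parabolic fixed points in different orbits of the deck group.

\subsection{Linking numbers.}\label{link}

We call $\im\zeta$ the {\it height} of $\zeta\in\C$. A path in $\C\setminus\{0\}$ is {\it rising} if it starts at negative height and ends at positive height. The continuous argument along such a path which starts in $(-\pi,0)$ ends in $((k-1)\pi,k\pi)$ for an odd integer $k$. We call $k$ the {\it number of half-turns} of the path. It is invariant under homotopy among rising paths.

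We now fix $f$, $F$, an edge $I$ and its line $L$. Identify $\R^2$ linearly with $\C$ in such a way that the endpoints of $I$ are
$$\rho_-=\rho-i,\qquad\rho_+=\rho+i,$$
and that $\rot(F)\subset\{\zeta:\re\zeta\leq\re\rho\}$. The lattice $\Z^2$ becomes a lattice $\Lambda\subset\C$. The group $G=\Z\times\Lambda$, written additively, acts on $\C$ by
$$g\zeta=F^q(\zeta)-p,\qquad g=(q,p).$$
Consider the real linear form
$$\lambda:\R\times\C\to\R,\qquad\lambda(q,p)=\re(q\rho-p).$$
If $q>0$ and $F^q-p$ has a fixed point, then $p/q\in\rot(F)$. Hence, for $(q,p)\in G$,
\begin{equation}\label{free}
q>0\ \text{ and }\ \lambda(q,p)<0\quad\Longrightarrow\quad F^q-p\ \text{ has no fixed point.}
\end{equation}

Lifting and iterating a suitable isotopy from the identity to $f$, we obtain a continuous family $(F_t)_{t\in\R}$ of homeomorphisms of $\C$ which commute with $\Lambda$ and satisfy $F_0=\id$ and $F_{t+1}=F_t\circ F$. Put
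$$X_\pm=\{\zeta\in\C:\ F_t(\zeta)/t\to\rho_\pm\ \text{ as }|t|\to\infty\}.$$
These sets are Borel, disjoint and $G$-invariant. The points $\rho_\pm$ are extreme in $\rot(F)$, so Proposition \ref{ext} gives ergodic measures $\mu_\pm$ realizing them. Their $\Lambda$-periodic lifts $\tilde\mu_\pm$ are $G$-invariant and locally finite. By Birkhoff's theorem for $f$ and $f^{-1}$, the measure $\tilde\mu_\pm$ is carried by $X_\pm$. For pairs, ``almost every'' refers to $\tilde\mu_-\times\tilde\mu_+$.

Let $z\in X_-$ and $w\in X_+$. Then $F_t(w)-F_t(z)=2it+o(|t|)$, so this path is rising on $[-T,T]$ for all large $T$. Its number of half-turns is the {\it linking number} $\ell(z,w)$. Since $F_t(g\zeta)=F_{t+q}(\zeta)-p$ for $g=(q,p)$, we have
\begin{equation}\label{inv}
\ell(gz,gw)=\ell(z,w)\qquad\text{for all }g\in G.
\end{equation}

The set $X_\pm$ is the increasing union of the bounded Borel sets
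$$X^m_\pm=\{\zeta\in X_\pm:\ |F_t(\zeta)-t\rho_\pm|\leq m+|t|/2\ \text{ for all }t\in\R\},\qquad m\geq1.$$

\begin{lema}\label{loc}
The restriction of $\ell$ to $X^m_-\times X^m_+$ is locally constant. In particular, $\ell$ is a Borel function.
\end{lema}

\begin{proof}
On this set $|F_t(w)-F_t(z)-2it|<2|t|$ for $|t|\geq3m$. So $\ell(z,w)$ is the number of half-turns on the fixed interval $[-3m,3m]$. On this interval the path depends continuously on $(z,w)$.
\end{proof}

\begin{lema}\label{far}
Let $z\in X_-$ and $w\in X_+$. Suppose that $g_n\in G$, $N_n\to+\infty$ and $g_n/N_n\to u\in\R\times\C$. For all large $n$, we have $\ell(g_nz,w)=1$ if $\lambda(u)<0$, and $\ell(g_nz,w)=-1$ if $\lambda(u)>0$.
\end{lema}

\begin{proof}
Write $u=(q,p)$ and $b=q\rho_--p$, so that $\re b=\lambda(u)$. By the definition of $X_\pm$,
$$F_t(w)-F_t(g_nz)=2it-N_nb+e_n(t),\qquad\sup_{t\in\R}\frac{|e_n(t)|}{|t|+N_n}\longrightarrow0,$$
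and $e_n(t)=o(|t|)$ for each fixed $n$. If $\re b\neq0$, there is $c>0$ with $|2it-N_nb|\geq c(|t|+N_n)$ for all $t$ and $n$. So for large $n$ and $T$, linear interpolation deforms our path on $[-T,T]$ to the vertical line $t\mapsto2it-N_nb$, among rising paths. This line makes $1$ half-turn if $\re b<0$, and $-1$ if $\re b>0$.
\end{proof}

\section{Two technical lemmas.}\label{tech}

The first lemma is a fixed point theorem in the plane, and the second applies it to $F^q-p$. We write $B(a,b)=\{\zeta:a<\im\zeta<b\}$. For distinct points $x,y\in S^1$, we write $[x,y]$ for the positively oriented closed arc from $x$ to $y$.

\begin{lema}\label{planar}
Let $(\phi_t)_{t\in[0,2]}$ be an isotopy of $\C$ from the identity to $H$, and let $O$ be an infinite closed discrete set with $H(O)=O$. Let $z,w,z',w'$ be distinct points of $O$ with $H(z')=z$ and $H(w')=w$. Write $\zeta_t=\phi_t(\zeta)$, and assume that:
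\begin{enumerate}
\item for $t\in[0,1]$, we have $w_t,z'_t\in B(0,4)$ and $w'_t,z_t\in B(-4,0)$, and no other point of $\phi_t(O)$ lies in $\overline{B(-4,4)}$;
\item for $t\in[1,2]$, we have $w'_t,z'_t\in B(-2,2)$, and no other point of $\phi_t(O)$ lies in $\overline{B(-2,2)}$;
\item the three paths
$$(w_t-z'_t)_{t\in[0,1]},\qquad(w'_t-z_t)_{t\in[0,1]},\qquad(w'_t-z'_t)_{t\in[1,2]}$$
are rising, and their respective numbers of half-turns $k_+,k_-,k_0$ satisfy $k_+k_0<0$ and $k_-k_0<0$.
\end{enumerate}
Then $H$ has a fixed point.
\end{lema}

\begin{proof}
Conjugating by $\zeta\mapsto-\overline\zeta$ if necessary, we assume that $k_0>0$ and $k_\pm<0$. We call the points of $\phi_t(O)$ {\it marked}.\\

{\bf I. Straightening the motion.}
We may replace $\phi_t$ by $\psi_t\phi_t\psi_0^{-1}$, where $(\psi_t)$ is a continuous family of homeomorphisms with $\psi_2=\psi_0$, since this replaces $H$ by a conjugate.

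By 1., 2. and the equality $\phi_2(O)=O$, at each time $t=0,1,2$ there is exactly one marked point in each of the bands
$$B(-4,-2),\quad B(-2,0),\quad B(0,2),\quad B(2,4).$$
Using a first family $(\psi_t)$ compactly supported in these four bands, we arrange that at these three times the four points are $-3i,-i,i,3i$. This preserves the hypotheses and the numbers $k_\pm,k_0$.

The space of ordered pairs of distinct points of an open band is homotopy equivalent to $\C\setminus\{0\}$ through the difference map. Hence each of the three motions of a pair in 3. is homotopic in its band, with fixed ends, to a rigid rotation. By isotopy extension, a second family $(\psi_t)$, supported in these bands and equal to the identity at $t=0,1,2$, reduces us to the following situation.
\begin{itemize}
\item For $t\in[0,1]$, the pair $\{i,3i\}$ turns about $2i$ through the angle $\pi k_+t$, and the pair $\{-i,-3i\}$ turns about $-2i$ through the angle $\pi k_-t$. There is no other marked point in $\overline{B(-4,4)}$.
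\item For $t\in[1,2]$, the pair $\{-i,i\}$ turns about $0$ through the angle $\pi k_0(t-1)$. There is no other marked point in $\overline{B(-2,2)}$.
\end{itemize}

{\bf II. Four points at infinity.}
Take $M$ and $\pi:\D\to M$ as in \ref{circle}. Then $\pi_t=\phi_t\circ\pi$ is an orientation preserving universal covering of $M_t=\C\setminus\phi_t(O)$. The origin is never marked, so we can choose a path $(o_t)_{t\in[0,2]}$ in $\D$ with $\pi_t(o_t)=0$. Rays of $M_t$ starting at $0$ will always be lifted by $\pi_t$, starting at $o_t$.

Suppose that such rays $\gamma_t$ vary continuously with $t$, and tend uniformly either to infinity or to a moving marked point. Lemma \ref{land}, applied to $\phi_t^{-1}\circ\gamma_t$, shows that the landing point of the lift of $\gamma_t$ is independent of $t$.

For $t=0,1,2$, consider the four straight rays
$$E=[0,+\infty),\qquad N=[0,i),\qquad W=-E,\qquad S=-N$$
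in $M_t$, and let $E_t,N_t,W_t,S_t\in S^1$ be the landing points of their lifts. These lifts are simple and meet only at $o_t$, so they cut $\D$ into four {\it quadrants}.

The closure of each quadrant contains at least two points of $S^1$. Indeed, the quadrant is bordered by the lift of a ray going to $\pm i$, and it contains the lift of a ray going to $\pm3i$. If two of the four landing points were equal, the corresponding lifts would form a Jordan curve meeting $S^1$ at one point and enclosing a quadrant, which is therefore impossible. So the four points are distinct, and their cyclic order is
$$E_t\to N_t\to W_t\to S_t\to E_t .$$

{\bf III. From time $0$ to time $1$.}
No marked point meets the real axis, so $E_0=E_1$ and $W_0=W_1$. The rays
$$\gamma_t(s)=2i-i(2-s)e^{i\pi k_+ts},\qquad s\in[0,1),$$
lie in $M_t$ and tend to the marked point which starts at $i$. As $\gamma_0=N$, the lift of $\gamma_1$ lands at $N_0$.

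Since $k_+<0$, the ray $\gamma_1$ leaves $0$ with negative real part and positive height. So its lift enters the quadrant between the lifts of $N$ and $W$. It cannot leave through the lift of $W$, because $\gamma_1(s)$ has positive height for $s>0$. If $\gamma_1(s)\in N$ with $s>0$, then $\gamma_1$ has made a non-zero number of full turns about $2i$. The loop which follows $\gamma_1$ up to this point and returns along $N$ has non-zero winding number about $3i$, so it is not contractible in $M_1$. Thus the lift of $\gamma_1$ does not meet the lift of $N$ again either.

It follows that $N_0\in[N_1,W_1]$. The same argument, turned through the angle $\pi$ and with $k_-$ in place of $k_+$, gives $S_0\in[S_1,E_1]$. Therefore
\begin{equation}\label{first}
[N_0,W_0]\subset[N_1,W_1],\qquad[S_0,E_0]\subset[S_1,E_1].
\end{equation}

{\bf IV. From time $1$ to time $2$.}
Let $N$ and $S$ turn with the pair $\{-i,i\}$. As $k_0$ is odd, we get $N_1=S_2$ and $S_1=N_2$. Put $\beta(s)=\min(1,\max(0,2-s))$. The rays
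$$\gamma'_t(s)=-s\,e^{i\pi k_0(t-1)\beta(s)},\qquad s\in[0,+\infty),$$
stay in $\overline{B(-2,2)}$ and avoid its two marked points, so they lie in $M_t$. As $\gamma'_1=W$, the lift of $\gamma'_2$ lands at $W_1$.

The ray $\gamma'_2$ follows $E$ for $s\leq1$ and then turns clockwise, since $k_0>0$. So its lift enters the quadrant between the lifts of $S$ and $E$. For $s>1$ the ray does not meet $S$. If $\gamma'_2(s)\in E$ with $s>1$, the loop which follows $\gamma'_2$ up to this point and returns along $E$ has non-zero winding number about $i$. As before, the lift stays in the quadrant.

Hence $W_1\in[S_2,E_2]$, and symmetrically $E_1\in[N_2,W_2]$. Therefore
\begin{equation}\label{second}
[N_1,W_1]\subset[S_2,E_2],\qquad[S_1,E_1]\subset[N_2,W_2].
\end{equation}

{\bf V. The fixed point.}
We have $H(\pi(o_2))=0=\pi(o_0)$, so $H|_M$ has a lift $\tilde H$ with $\tilde H(o_2)=o_0$. By Proposition \ref{nielsen}, it extends to an orientation preserving homeomorphism of $\overline\D$. Since $\pi\circ\tilde H=\pi_2$, it sends the lifts of the four rays at time $2$ to their lifts at time $0$. So it sends $E_2,N_2,W_2,S_2$ to $E_0,N_0,W_0,S_0$. By (\ref{first}) and (\ref{second}),
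$$\tilde H([N_0,W_0])\subset[S_0,E_0],\qquad\tilde H([S_0,E_0])\subset[N_0,W_0].$$

These two arcs are disjoint, so $\tilde H$ has a point of period exactly $2$ on $S^1$. An orientation preserving homeomorphism of the circle with such a point has no fixed point. The fixed point of $\tilde H$ given by Brouwer's theorem therefore lies in $\D$, and it projects to a fixed point of $H$.
\end{proof}

We return to the setting of \ref{link}, and introduce the open convex cone
$${\cal C}=\{(q,p)\in\R\times\C:\ |q\rho-p|<q/100\}.$$

\begin{lema}\label{three}
For every $z\in X_-$ and $w\in X_+$ there is $q_0$ with the following property. Let $h=(q,p)\in G\cap{\cal C}$ satisfy $q\geq q_0$ and $\lambda(h)<0$. Then at least one of the numbers $\ell(hz,w)$ and $\ell((-h)z,w)$ has the same sign as $\ell(z,w)$.
\end{lema}

\begin{proof}
Choose $K>0$ such that $|F_t(z)-t\rho_-|$ and $|F_t(w)-t\rho_+|$ are at most $K+|t|/100$ for all $t$, and let $q_0=50K$. Given $h$ as in the statement, put
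$$H=F^q-p,\qquad\Theta_t=\frac4q\,(F_{qt}-tp),\qquad z^j=H^{-j}(z),\qquad w^j=H^{-j}(w).$$
Then $\Theta_{t+1}=\Theta_t\circ H$. Using $h\in{\cal C}$ and $q\geq q_0$, we get for all $t\in\R$ and $j\in\Z$
\begin{equation}\label{est}
\big|\Theta_t(z^j)+4i(t-j)\big|,\ \ \big|\Theta_t(w^j)-4i(t-j)\big|\ \leq\ \frac{4|t-j|+4}{50}.
\end{equation}

We will apply Lemma \ref{planar} to the isotopy
$$\phi_s=\Theta_{1/4+s/2}\circ\Theta_{1/4}^{-1},\qquad s\in[0,2],$$
which ends at $\Theta_{1/4}H\Theta_{1/4}^{-1}$. The set $O=\Theta_{1/4}(\{z^j,w^j:j\in\Z\})$ is invariant under $\phi_2$. By (\ref{est}), it is infinite, closed and discrete. The roles of $z,w,z',w'$ are played by the images of $z^0,w^0,z^1,w^1$ under $\Theta_{1/4}$.

Estimate (\ref{est}) says that each marked point is within $(|Y|+4)/50$ of a model point $iY$. At time $s$ we have $Y=4j-1-2s$ for $z^j$, and $Y=-(4j-1-2s)$ for $w^j$. If $|c|\leq4$ and $|Y-c|\geq1$, the error is smaller than $|Y-c|$. The marked point and its model are then strictly on the same side of the line of height $c$. This applies to $c=0,\pm4$ when $s\in[0,1]$, and to $c=\pm2$ when $s\in[1,2]$. Hypotheses 1. and 2. follow, since the model points satisfy them.

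Now let $(j,k)$ be $(1,0)$, $(0,1)$ or $(1,1)$, and put $t_*=(j+k)/2$. By (\ref{est}), for $|t-t_*|\geq1/4$ we have
$$\big|\Theta_t(w^k)-\Theta_t(z^j)-8i(t-t_*)\big|\leq\frac{8|t-t_*|+12}{50}<8|t-t_*|.$$
So the path $\Theta_t(w^k)-\Theta_t(z^j)=\frac4q\big(F_{qt}(w^k)-F_{qt}(z^j)\big)$ has negative height for $t\leq t_*-1/4$, and positive height for $t\geq t_*+1/4$. Between these times it is rising, and makes $\ell(z^j,w^k)$ half-turns. These are the three paths of hypothesis 3., and (\ref{inv}) gives
$$k_+=\ell((-h)z,w),\qquad k_-=\ell(hz,w),\qquad k_0=\ell(z,w).$$

If $k_+$ and $k_-$ both had the sign opposite to that of $k_0$, then $H$ would have a fixed point by Lemma \ref{planar}. This is excluded by (\ref{free}).
\end{proof}

\section{Proof of the main result}\label{proof}

We keep the notation of \ref{link}. The proof has two parts. First we show that for almost every pair $(z,w)$, the sign of $\ell(gz,w)$ is a monotone function of $\lambda(g)$. This holds for any edge. It gives typical points a real coordinate, such that comparing coordinates tells on which side a fast orbit passes a slow one. Then we show that, if Theorem \ref{main} fails, the coordinates of both kinds of points are distributed like Lebesgue measure. This is incompatible with the local constancy of $\ell$.

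\subsection{The linking numbers are ordered.}

We say that $(z,w)\in X_-\times X_+$ is {\it returning} if there is a sequence $k_n=(q_n,p_n)$ in $G$ such that
$$q_n\to+\infty,\qquad p_n/q_n\to\rho,\qquad\lambda(k_n)\to0,\qquad\ell(k_nz,w)=\ell(z,w).$$

\begin{lema}\label{ret}
Almost every pair is returning.
\end{lema}

\begin{proof}
The map $T=f\times f^{-1}$ preserves $\mu_-\times\mu_+$. The function
$$\varphi(z,w)=\re\big(F(z)-z+w-F^{-1}(w)-2\rho\big)$$
is well defined on $\T^2\times\T^2$. Its Birkhoff sums
$$S_n\varphi(z,w)=\re\big(F^n(z)-z+w-F^{-n}(w)-2n\rho\big)$$
are $o(n)$ almost everywhere.

Fix $\eta>0$. By Lemma \ref{loc}, we can cover $X_-\times X_+$ by countably many Borel products $A\times B\subset X_-\times X_+$ on which $\ell$ is constant, with $A$ and $B$ of diameter less than $\eta$. Apply Proposition \ref{atk} to the projection of $A\times B$. For almost every $(z,w)\in A\times B$, there are infinitely many $n$, and vectors $p',p''\in\Lambda$ depending on $n$, such that
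$$F^n(z)-p'\in A,\qquad F^{-n}(w)+p''\in B,\qquad|S_n\varphi(z,w)|<\eta .$$
Put $k=(2n,p'+p'')$. By (\ref{inv}),
$$\ell(kz,w)=\ell\big(F^n(z)-p',\,F^{-n}(w)+p''\big)=\ell(z,w).$$
The vectors $p'$ and $p''$ are within $\eta$ of $F^n(z)-z$ and $w-F^{-n}(w)$ respectively. Hence $|\lambda(k)|<3\eta$, and $(p'+p'')/2n\to\rho$ as $n\to\infty$. To conclude, let $\eta$ run through a sequence tending to $0$.
\end{proof}

We say that $(z,w)\in X_-\times X_+$ is {\it ordered} if, for all $g_+,g_-\in G$,
$$\ell(g_+z,w)>0>\ell(g_-z,w)\quad\Longrightarrow\quad\lambda(g_+)\leq\lambda(g_-).$$

\begin{prop}\label{order}
Almost every pair is ordered.
\end{prop}

\begin{proof}
The group $G$ is countable and preserves $\tilde\mu_-$. So by Lemma \ref{ret} it suffices to consider a pair $(z,w)$ such that $(gz,w)$ is returning for every $g\in G$. Let $\sigma(g)\in\{-1,1\}$ be the sign of $\ell(gz,w)$. Suppose that
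$$\sigma(g_+)=1,\qquad\sigma(g_-)=-1,\qquad\lambda(g_+)>\lambda(g_-),$$
and put $d=g_--g_+$, so that $\lambda(d)<0$.

Let $k_n=(q_n,p_n)$ be a sequence as in the definition, for the returning pair $(g_-z,w)$. Choose $\varepsilon>0$ such that $u=(1,\rho)+2\varepsilon d$ lies in $\cal C$, and let $J_n=\lfloor\varepsilon q_n\rfloor$. Consider the elements
$$h_r=k_n+rd,\qquad1\leq r\leq2J_n .$$
As $n\to\infty$, the points $h_r/q_n$ approach uniformly the segment from $(1,\rho)$ to $u$, which is a compact subset of $\cal C$. Moreover $\lambda(h_r)\leq\lambda(k_n)+\lambda(d)$, which is negative for large $n$. So for large $n$, Lemma \ref{three} applies to every $h_r$, and to both pairs $(g_+z,w)$ and $(g_-z,w)$.

For such $n$ we claim that
\begin{equation}\label{chain}
\sigma(g_-+k_n+2jd)=-1\qquad\text{for }0\leq j\leq J_n .
\end{equation}
For $j=0$ this holds by the choice of $k_n$. Suppose that it holds for some $j<J_n$, that is, $\sigma(g_++h_{2j+1})=-1$. Since $\sigma(g_+)=1$, Lemma \ref{three} gives
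$$\sigma(g_+-h_{2j+1})=1 .$$
But $g_+-h_{2j+1}=g_--h_{2j+2}$. Since $\sigma(g_-)=-1$, a second application of the lemma gives
$$\sigma(g_-+h_{2j+2})=-1,$$
which is (\ref{chain}) for $j+1$.

Finally, $(g_-+k_n+2J_nd)/q_n$ tends to $u$, and $\lambda(u)=2\varepsilon\lambda(d)<0$. By Lemma \ref{far}, $\sigma(g_-+k_n+2J_nd)=1$ for large $n$. This contradicts (\ref{chain}).
\end{proof}

\subsection{Lines with one rational point.}

We now prove Theorem \ref{main}. {\bf Assume that $\overline L$ has exactly one rational point, and that it is neither $\rho_-$ nor $\rho_+$.}

A non-zero element $(q,p)\in G$ satisfies $\lambda(q,p)=0$ exactly when either $q\neq0$ and $p/q\in L$, or $q=0$ and $p$ is parallel to $L$. So our assumption means that $G\cap\ker\lambda$ is infinite cyclic, and that its generator $\kappa=(q,p)$ satisfies
\begin{equation}\label{notend}
q\rho_\pm-p\neq0 .
\end{equation}
In particular, $\lambda(G)$ has rank two.\\

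{\bf I. The coordinates.}
The set of ordered pairs is Borel, and it is invariant under $G\times G$ by (\ref{inv}). On this set we define the Borel function
$$\tau(z,w)=\sup\{\lambda(g):\ g\in G,\ \ell(gz,w)>0\}.$$
It is finite, because $\ell(gz,w)$ takes both signs by Lemma \ref{far}. Taking $g_+=0$ or $g_-=0$ in the definitions, we see that $\ell>0$ implies $\tau\geq0$, and that $\ell<0$ implies $\tau\leq0$. Thus
\begin{equation}\label{sign}
\ell(z,w)\ \text{ has the sign of }\ \tau(z,w)\ \text{ whenever }\ \tau(z,w)\neq0 .
\end{equation}
Moreover, (\ref{inv}) gives
$$\tau(gz,g'w)=\tau(z,w)-\lambda(g)+\lambda(g').$$

By Proposition \ref{order} and Fubini's theorem, we can choose $z_0$ and $w_0$ such that the functions $\xi_-=-\tau(\cdot,w_0)$ and $\xi_+=\tau(z_0,\cdot)$ are defined on $G$-invariant sets of full measure for $\tilde\mu_-$ and $\tilde\mu_+$ respectively. They satisfy
\begin{equation}\label{equiv}
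\xi_\pm(g\zeta)=\xi_\pm(\zeta)+\lambda(g).
\end{equation}

The function $\tau(z,w)-\xi_+(w)+\xi_-(z)$ is invariant under $G\times G$. So it descends to a function on $\T^2\times\T^2$ which is invariant under both $f\times\id$ and $\id\times f$. As $\mu_-$ and $\mu_+$ are ergodic, it is constant almost everywhere. Adding this constant to $\xi_+$, we obtain
\begin{equation}\label{diff}
\tau(z,w)=\xi_+(w)-\xi_-(z)\qquad\text{for almost every }(z,w).
\end{equation}

{\bf II. Their distribution.}

\begin{lema}\label{leb}
A Borel set $Z\subset\R$ satisfies $\tilde\mu_\pm(\xi_\pm^{-1}(Z))=0$ if and only if it has Lebesgue measure zero.
\end{lema}

\begin{proof}
We fix a sign and drop it from $X_\pm$, $\tilde\mu_\pm$ and $\xi_\pm$. Choose $e=(0,v)\in G$ with $a=\lambda(e)>0$, and let $G_0$ be the subgroup generated by $e$ and $\kappa$. The vector $b=q\rho_\pm-p$ is purely imaginary, and non-zero by (\ref{notend}). As $\re v\neq0$, we can write each $\zeta\in\C$ as $x(\zeta)v+y(\zeta)b$ with real coordinates.

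For $\zeta\in X$ we have $y((n\kappa)\zeta)/n\to1$ as $|n|\to\infty$. So there is a least $n\in\Z$ with $y((n\kappa)\zeta)\geq0$. Since $e$ preserves $y$ and decreases $x$ by $1$, the images under $G_0$ of the Borel set
$$D=\{\zeta\in X:\ 0\leq x(\zeta)<1,\ \ y(\zeta)\geq0,\ \ y((-n\kappa)\zeta)<0\ \text{ for all }n\geq1\}$$
form a partition of $X$. The set $D$ is bounded, because $\kappa$ moves points by a bounded distance. Hence $0<\tilde\mu(D)<\infty$.

By (\ref{equiv}), the map $\xi\bmod a$, with values in $\R/a\Z$, is $G_0$-invariant. Let $\nu$ be the image of $\tilde\mu|_D$ under this map. Any other Borel fundamental domain of $G_0$ gives the same measure $\nu$, since it is obtained by cutting $D$ into countably many pieces and moving them by $G_0$. This applies to $gD$ for every $g\in G$, so $\nu$ is invariant under the rotation by $\lambda(g)$. As $\lambda(G)$ has rank two, one of these rotations is irrational. Therefore $\nu$ is a positive multiple of Lebesgue measure.

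Finally, $e$ preserves $\tilde\mu$. So $\xi^{-1}(Z)$ is null if and only if $\xi^{-1}(Z+a\Z)$ is null. The latter set is $G_0$-invariant, and it is null if and only if $\nu(Z\bmod a)=0$.
\end{proof}

{\bf III. The contradiction.}
For a bounded Borel set $A\subset X_\pm$, Lemma \ref{leb} shows that the image of $\tilde\mu_\pm|_A$ under $\xi_\pm$ has a density with respect to Lebesgue measure. Let $P(A)\subset\R$ be the set where this density is positive, defined up to a null set.

By inner regularity, $\tilde\mu_\pm$ is carried by countably many compact sets, each contained in some $X^m_\pm$. By Lemma \ref{leb}, for each of the two signs the corresponding sets $P(\cdot)$ cover almost all of $\R$. So there are $m$ and compact sets $C_\pm\subset X^m_\pm$ such that $P(C_-)\cap P(C_+)$ has positive measure.

By Lemma \ref{loc}, $\ell$ is locally constant on the compact set $C_-\times C_+$. We can therefore partition $C_-$ and $C_+$ into finitely many Borel pieces, so small that $\ell$ is constant on the product of any piece of $C_-$ with any piece of $C_+$. For two of these pieces $A\subset C_-$ and $B\subset C_+$, the set $P(A)\cap P(B)$ has positive measure. Choose $c\in\R$ such that it has positive measure on each side of $c$. Then both sets
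$$\{(z,w)\in A\times B:\ \xi_-(z)<c<\xi_+(w)\},$$
$$\{(z,w)\in A\times B:\ \xi_+(w)<c<\xi_-(z)\}$$
have positive measure. By (\ref{sign}) and (\ref{diff}), $\ell$ is positive almost everywhere on the first and negative almost everywhere on the second. But $\ell$ is constant on $A\times B$. This contradiction proves the first assertion of Theorem \ref{main}.

For the second assertion, suppose that $I$ has rational slope. The point at infinity of $\overline L$ is rational and is not an endpoint of $I$, so $\overline L$ has another rational point. A line of rational slope through a point of $\Q^2$ has a dense set of rational points. \qed

\section{Proof of Corollaries \ref{fmc} and \ref{poly}}\label{last}

\begin{proof}[Proof of Corollary \ref{fmc}]
Apply Theorem \ref{main} to $I=\rot(F)$. If the slope is rational, we are in case 1. If it is irrational, $\overline L$ has at most one rational point. We are in case 2. if it has one, and in case 3. if it has none.
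\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
Kwapisz \cite{kw1} proved that every convex polygon with rational vertices is a rotation set. Conversely, suppose that the polygon is a rotation set. Each side is an edge of rational slope, so by Theorem \ref{main} it lies on a line defined over $\Q$. Each vertex is the intersection of two non-parallel such lines, and is therefore rational.
\end{proof}

\end{document}
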